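\documentclass{amsart}
\usepackage{a4wide,amssymb}

\def\AA{\mathcal A}\def\BB{\mathcal B}\def\EE{\mathcal E}\def\GG{\mathcal G}
\def\HH{\mathcal H}\def\KK{\mathcal K}\def\LL{\mathcal L}\def\NN{\mathcal N}
\def\OO{\mathcal O}\def\RR{\mathcal R}\def\SS{\mathcal S}\def\TT{\mathcal T}
\def\WW{\mathcal W}\def\XX{\mathcal X}\def\fQ{\mathfrak Q}\def\bZ{\mathbb Z}
\def\Db{D^b}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\rep}{rep}\DeclareMathOperator{\nilp}{nilp}
\DeclareMathOperator{\fmod}{mod}\DeclareMathOperator{\qgr}{qgr}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
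\numberwithin{equation}{section}

\begin{document}

\title{Classification of Ext-finite hereditary abelian categories}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{16G20; 18E10; 18G80; 14A22}

\begin{abstract}
We classify all Ext-finite hereditary abelian categories over an algebraically closed field up to derived equivalence. We assume neither Serre duality, nor a chain condition, nor finite generation. A connected such category is derived equivalent to the parabolic sheaves on a smooth projective curve with arbitrary linearly ordered sets of weights, or to the representations of a directed system of finite quivers.

Categories of the second kind have no moduli. We classify them up to equivalence by combinatorial data which do not depend on the field.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix an algebraically closed field $k$. This paper classifies, up to derived equivalence, all $k$-linear Ext-finite hereditary abelian categories. These are the homological counterparts of smooth projective curves, and their classification is a long-running project in representation theory and noncommutative geometry \cite{SVdB}.

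\medskip
The closest earlier results are the following.
\begin{enumerate}
\item Happel \cite{Ha} treats categories with a tilting object.
\item Reiten and Van den Bergh \cite{RVdB} treat noetherian categories with Serre duality. Ringel \cite{Ri} found derived equivalence classes outside their list.
\item Among categories with Serre duality, van Roosmalen treats those which are directed \cite{vR08}, uniserial \cite{vR12} or numerically finite \cite{vR16}. Berg and van Roosmalen \cite{BvR} treat those generated by preprojective objects.
\item Elagin and Lunts \cite{EL} and Elagin \cite{El} describe the thick subcategories on curves and on weighted curves.
\end{enumerate}
In (1)--(3) a Serre functor is available and a further restriction is imposed, while (4) takes place inside a known category. We impose no condition beyond Ext-finiteness.

\medskip
Two families of categories appear in the answer.

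Let $X$ be a smooth projective curve, and let $\LL=(\LL_x)_{x\in X}$ be any family of linearly ordered sets, possibly empty. We write $\coh(X,\LL)$ for the category of parabolic coherent sheaves whose weights at $x$ are taken from $\LL_x$, each sheaf using finitely many weights (\S\ref{s:parabolic}). When $\bigsqcup_x\LL_x$ is finite, this is the category of coherent sheaves on a weighted projective curve.

For a finite quiver $Q$, possibly with loops and oriented cycles, let $\nilp Q$ be the category of finite-dimensional nilpotent representations. A \emph{substitution} $Q\to Q'$ replaces the vertices of $Q$ by real Schur roots of $Q'$ with its loops deleted, subject to numerical conditions (Definition \ref{d:substitution}). A \emph{quiver system} $\fQ=(Q_t)$ is a directed system of finite quivers and substitutions. We will attach to it a category $\rep\fQ$, which is a directed union of the categories $\nilp Q_t$.

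Our main result is the following (Theorem \ref{t:main} in the text).

\begin{theorem}\label{t:intro1}
Every connected Ext-finite hereditary abelian category is derived equivalent to a category $\coh(X,\LL)$ or to a category $\rep\fQ$.
\end{theorem}

Embeddings between categories $\nilp Q$ vary in continuous families, so one might expect their directed unions to have moduli. They have none. Say that a hereditary category is \emph{of quiver type} if each of its finitely generated wide subcategories is a length category. Say that two quiver systems are \emph{equivalent} if both are cofinal in a third. The following is Theorem \ref{t:systems}.

\begin{theorem}\label{t:intro2}
The assignment $\fQ\mapsto\rep\fQ$ is a bijection from equivalence classes of quiver systems to equivalence classes of Ext-finite hereditary categories of quiver type. In particular, the classification of these categories is the same over all algebraically closed fields.
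\end{theorem}

This is analogous to the classification of unions of semisimple algebras by Bratteli diagrams and dimension groups \cite{Ell}. The second family is much larger than the earlier lists. Example \ref{e:exotic} gives a member for which no derived equivalent hereditary category has a simple or a directing object.

\medskip
Here is an outline of the proof. Write $e(X)=\dim\Ext^1(X,X)$.

\medskip\noindent\textbf{Step 1.} We replace Auslander--Reiten theory by inequalities (\S\ref{s:ineq}). The main one says that $\dim\Hom(X,N)\le\dim\Ext^1(N,X)$ for a non-exceptional brick $N$, unless an exceptional subobject of $N$ violates this.

\medskip\noindent\textbf{Step 2.} If there are no exceptional objects, the symmetrized Euler form is therefore non-positive. It either bounds lengths or detects a spherical object, from which we construct a curve (\S\ref{s:noexc}).

\medskip\noindent\textbf{Step 3.} A finitely generated category loses all its exceptional objects after finitely many perpendicular reductions (\S\ref{s:fg}). To see this we minimize $e(N)$ over objects $N$ whose subquotients generate. This imitates the passage to Kac's fundamental region, without a length function to guarantee termination. It determines the finitely generated pieces of any category.

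\medskip\noindent\textbf{Step 4.} If all pieces are length categories, we select a cofinal family of pieces whose inclusions are rigid. A compactness property of algebraic groups then recovers the whole category from numerical data (\S\ref{s:systems}).

\medskip\noindent\textbf{Step 5.} In the remaining case, the pieces are weighted curves which differ only in their weights, and we glue them (\S\ref{s:parabolic}).

\section{Notations and conventions}

All categories are essentially small, and all categories and functors are $k$-linear. From now on a \emph{hereditary category} is an abelian category with $\Ext^2=0$ in which $\Hom$ and $\Ext^1$ are finite-dimensional. The letter $\AA$ denotes such a category. We put
\begin{gather*}
h(X,Y)=\dim\Hom(X,Y),\qquad e(X,Y)=\dim\Ext^1(X,Y),\qquad e(X)=e(X,X),\\
\chi(X,Y)=h(X,Y)-e(X,Y),\qquad (X,Y)=\chi(X,Y)+\chi(Y,X).
\end{gather*}
We constantly use that, for a subobject $X'\subseteq X$ and a quotient $Y\to Y'$,
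\begin{equation}\label{eq:onto}
\Ext^1(X,Y)\to\Ext^1(X',Y')\quad\text{is surjective.}
\end{equation}

An object $X$ is a \emph{brick} if $\End X=k$, \emph{rigid} if $e(X)=0$, and \emph{exceptional} if it is both. Two objects are \emph{Hom-orthogonal} if $\Hom$ vanishes in both directions, and \emph{orthogonal} if $\Ext^1$ does too. The perpendicular categories $\XX^\perp$ and ${}^\perp\XX$ are defined by the vanishing of both $\Hom$ and $\Ext^1$. The \emph{trace} of $X$ in $Y$ is the image of $\Hom(X,Y)\otimes X\to Y$.

A full subcategory is \emph{wide} if it is closed under kernels, cokernels and extensions. We write $\langle\XX\rangle$ for the wide subcategory generated by $\XX$, and call $\AA$ \emph{finitely generated} if $\AA=\langle G\rangle$ for an object $G$. We write $\SS(\XX)$ for the Serre subcategory generated by $\XX$; its objects have finite filtrations by subquotients of objects of $\XX$. An \emph{exceptional subcategory} is a wide subcategory generated by a finite exceptional sequence.

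A category is \emph{connected} if it is nonzero and not a product of two nonzero categories. Its connected direct factors are its \emph{blocks}. Curves are connected, smooth and projective.

\section{Preliminaries}

We use the following known facts.
\begin{enumerate}
\item[(P1)] The map $\BB\mapsto\Db\BB$ identifies the wide subcategories of $\AA$ with the thick subcategories of $\Db\AA$ \cite{Br}.
\item[(P2)] Let $\HH\subseteq\Db\AA$ be a full additive subcategory with $\Hom(\HH,\HH[n])=0$ for $n<0$, such that every object is a sum of shifts of objects of $\HH$. Then $\HH$ is hereditary and $\Db\HH\simeq\Db\AA$ \cite{CR}. We call $\HH$ a \emph{heart}. Tilting at a split torsion pair gives a heart.
\item[(P3)] Pairwise Hom-orthogonal bricks generate a wide length subcategory of which they are the simple objects. A finitely generated hereditary length category is equivalent to $\nilp Q$, where $Q$ is its finite Ext-quiver \cite[Theorems B, C]{El}.
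\item[(P4)] The indecomposable summands of a rigid object are exceptional and can be ordered into an exceptional sequence \cite{HR}.
\item[(P5)] Call $\AA$ \emph{saturated} if $\Db\AA$ is saturated in the sense of \cite{BK}. The categories $\fmod k$ and $\coh X$ are saturated. Saturatedness passes to admissible subcategories, and to a category from the components of a semiorthogonal decomposition. A saturated subcategory is admissible, and a saturated category has a Serre functor \cite{BK}. It then has nonzero projectives if and only if it has nonzero injectives. If it has neither, the Auslander--Reiten translation $\tau$ is an autoequivalence of $\AA$ \cite{RVdB}.
\item[(P6)] A connected hereditary category with a Serre functor, whose Euler form has finite rank, is derived equivalent to a tube, to $\nilp Q$ with $Q$ finite acyclic, or to a weighted projective curve \cite[Theorem 1]{vR16}. This includes the theorem of \cite{Ha}.
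\item[(P7)] Let $Q$ be connected, acyclic and wild. For regular indecomposables $X,Y$ one has $\Hom(X,\tau^nY)\ne0$ for $n\gg0$ \cite{Ba}. Almost all preprojective indecomposables are sincere. No indecomposable of $\Db\nilp Q$ is $\tau$-periodic.
\end{enumerate}
We also use Hopf's lemma: if a bilinear map $U\times V\to W$ of nonzero finite-dimensional spaces has no zero divisors, then $\dim W\ge\dim U+\dim V-1$.

\begin{lemma}\label{l:adjoint}
Let $\WW\subseteq\AA$ be wide, and suppose that $\Db\WW\to\Db\AA$ has a left adjoint $\pi$. For $X\in\AA$ we have $\pi X\cong X'\oplus P[1]$ with $X',P\in\WW$ and $P$ projective in $\WW$. If $\WW$ has no nonzero projectives, then $\pi$ is exact and its kernel ${}^\perp\WW$ is a Serre subcategory.
\end{lemma}

\begin{proof}
For $W\in\WW$ we have $\Hom(\pi X,W[n])=\Hom(X,W[n])=0$ unless $n\in\{0,1\}$. Apply this to the cohomology objects of $\pi X$, which are direct summands up to shift.
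\end{proof}

Dually, a right adjoint takes $X$ to $X'\oplus J[-1]$ with $J$ injective in $\WW$. For an exceptional subcategory $\EE$ we write
\[
X_\EE\to X\to\pi X\to X_\EE[1]
\]
for the triangle with $X_\EE\in\Db\EE$ and $\pi X\in\Db(\EE^\perp)$, and call $\pi X$ the \emph{projection} of $X$.

\begin{lemma}\label{l:factor}
\begin{enumerate}
\item A saturated Serre subcategory $\BB\subseteq\AA$ without nonzero projectives is a direct factor of $\AA$.
\item Let $\BB$ be connected and saturated, with Euler form of finite rank. If $\BB$ has a nonzero projective, then $\BB\simeq\nilp Q$ with $Q$ finite acyclic.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Both adjoints of $\BB\to\AA$ are exact. Let $X\in\BB^\perp$ and let $\pi$ be the left adjoint. The map $X\to\pi X$ is an epimorphism because $\BB$ is Serre. Its kernel $X'$ satisfies $\Hom(\BB,X')=0$, so the right adjoint kills $X'$ and $X'\in\BB^\perp$. Hence $\pi X\in\BB\cap\BB^\perp=0$. Thus $\BB$ and $\BB^\perp$ are orthogonal, and they generate $\AA$.

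(2) By (P4) there are finitely many indecomposable projectives. Let $P$ be their sum. Then $P^\perp$ is a saturated Serre subcategory. Suppose that $R$ is projective in $P^\perp$, and choose $0\to P^n\to R'\to R\to0$ with $\Ext^1(R',P)=0$. Every object is an extension of an object of $P^\perp$ by a quotient of some $P^m$, so $R'$ is projective. Since $\Hom(P,R)=0$, we get $R=0$. By (1), $P^\perp=0$, so $P$ is a projective generator.
\end{proof}

\begin{lemma}\label{l:generate}
Let $\AA$ be finitely generated, let $\TT$ be an exceptional subcategory, and let $N\in\TT^\perp$ satisfy $\AA=\SS(\TT,N)$. Then $\TT^\perp$ is generated by one of its projective objects together with finitely many subobjects of $N$ in $\TT^\perp$.

Consequently, if $T$ is a rigid object of any hereditary category, every object of $\SS(T)$ lies in an exceptional subcategory of $\SS(T)$.
\end{lemma}

\begin{proof}
The category $\AA$ is generated by finitely many subobjects $A\subseteq M$, where $M=N$ or $M\in\TT$. Their projections generate $\Db(\TT^\perp)$. Now $\pi M$ is $N$ or $0$. The object $H^{-1}\pi A$ is projective, and so is the kernel $H^{-1}\pi(M/A)$ of $H^0\pi A\to\pi M$. This gives the first claim.

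An object of $\SS(T)$ lies in a category generated by $T$ and finitely many of its subobjects. Apply the first claim to this category with $\TT=\langle T\rangle$ and $N=0$, and use (P4).
\end{proof}

\section{Subobjects and self-extensions}\label{s:ineq}

The first part of the next lemma is a form of Mukai's lemma \cite{Mu}.

\begin{lemma}\label{l:mukai}
Let $0\to Y\to X\to C\to0$ be exact.
\begin{enumerate}
\item We have $e(Y)+e(C)\le e(X)+\chi(Y,C)$.
\item If the sequence does not split, then $e(X)<e(Y\oplus C)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\rho$ be the rank of $\Ext^1(X,Y)\to\Ext^1(X,X)$, and $r$ the rank of $\Hom(X,C)\to\Hom(Y,C)$. The long exact sequences give
\[
e(C)=e(X,C)+\chi(Y,C)-r=e(X)-\rho+\chi(Y,C)-r.
\]
The map $\Ext^1(X,Y)\to\Ext^1(Y,Y)$ is surjective. The kernel of $\Ext^1(X,Y)\to\Ext^1(X,X)$ comes from $\Hom(X,C)$, so its image in $\Ext^1(Y,Y)$ has dimension at most $r$. Thus $e(Y)\le\rho+r$.

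(2) We have $e(X)\le e(X,Y)+e(X,C)$ and $e(X,C)\le e(Y,C)+e(C)$. Also $e(X,Y)<e(Y)+e(C,Y)$, since the class of the sequence vanishes in $\Ext^1(X,Y)$.
\end{proof}

For a brick $I$, let $\GG(I)$ consist of the objects with a finite filtration by quotients of $I$. A proper quotient of $I$ has no nonzero map to $I$. Hence a nonzero map from an object of $\GG(I)$ to $I$ is an epimorphism. If $I$ is not exceptional, then $\chi(Y,I)\le0$ for all $Y\in\GG(I)$.

\begin{lemma}\label{l:torsion}
For a brick $I$, at least one of the following holds.
\begin{enumerate}
\item[(i)] Every $X$ has a subobject $Y\in\GG(I)$ with $\Hom(I,X/Y)=0$.
\item[(ii)] The dual statement, which is (i) for the opposite category.
\end{enumerate}
\end{lemma}

\begin{proof}
If $I$ is exceptional, the trace of $I$ gives (i). Let $I$ be non-exceptional, and suppose that (i) fails for $X$. Then there is an infinite chain $0=Y_0\subset Y_1\subset\cdots$ in $X$ whose factors $Q_n=Y_n/Y_{n-1}$ are nonzero quotients of $I$. We have
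\[
-\sum_{j\le n}\chi(Q_j,I)=\chi(X/Y_n,I)-\chi(X,I)\le h(X,I)-\chi(X,I).
\]
After replacing $X$ by some $X/Y_n$, we may thus assume that $\chi(Q_n,I)=0$ for all $n$.

If $Q_n$ is a proper quotient of $I$, then $\Ext^1(Q_n,I)=0$. Hence $\Ext^1(Q_n,\GG(I))=0$ and $Y_n\cong Y_{n-1}\oplus Q_n$. This happens at most $h(I,X)$ times. Replacing $X$ again, we may assume that all $Q_n\cong I$. Then $e(I)=1$, so $\langle I\rangle$ is the category of nilpotent $k[x]$-modules, and $X$ has subobjects $Y_n\in\langle I\rangle$ of every length $n$.

If (ii) fails too, some $X'$ has quotients $Z_n\in\langle I\rangle$ of every length $n$. Then $h(X',X)\ge h(Z_n,Y_n)\ge n$ for all $n$, which is absurd.
\end{proof}

Every nonzero object has a brick which is both a subobject and a quotient: take a nonzero image of an endomorphism whose endomorphism ring has least dimension. Suppose that $X$ has a nonzero endomorphism of square zero. Applying this remark to its image, we obtain a brick $I$ and maps
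\begin{equation}\label{eq:IXI}
I\hookrightarrow X\overset{u}{\twoheadrightarrow}I\quad\text{with zero composition.}
\end{equation}
If $X$ has no such endomorphism, it is a sum of pairwise Hom-orthogonal bricks.

\begin{lemma}\label{l:redundant}
In the situation \eqref{eq:IXI}, assume one of the following.
\begin{enumerate}
\item $I$ is not exceptional.
\item $I$ is exceptional, it is not a summand of $X$, and $e(I,X)+e(X,I)>0$.
\end{enumerate}
Then there is an exact sequence $0\to Y\to X\to C\to0$ with $Y,C\ne0$ and $\chi(Y,C)\le0$, such that one of the objects $X'\in\{Y,C\}$ satisfies $X\in\SS(X')$ and $e(X')<e(X)$.
\end{lemma}

\begin{proof}
(1) By duality we may assume Lemma \ref{l:torsion}(i). Let $K=\ker u$, and choose $Y\subseteq K$ in $\GG(I)$ with $\Hom(I,K/Y)=0$. Then $I\subseteq Y$. Also $I$ is a quotient of $C=X/Y$, so $X\in\SS(C)$. We have
\[
\chi(Y,C)=\chi(Y,K/Y)+\chi(Y,I)\le\chi(Y,I)\le0.
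\]
If $\chi(Y,I)<0$, Lemma \ref{l:mukai} gives $e(C)<e(X)$. Otherwise $h(Y,I)=e(Y,I)\ge e(I)>0$. Then $I$ is both a subobject and a quotient of $Y$, so $e(Y)\ge e(I)>0$, and the same conclusion follows.

(2) By duality assume $e(I,X)>0$. Let $Y$ be the trace of $I$ and $C=X/Y$. Since $I$ is not a summand, $u(Y)=0$, so $X\in\SS(C)$. Since $\Ext^1(I,Y)=0$, we have $\Hom(Y,C)=0$ and $e(Y,C)\ge e(I,C)=e(I,X)>0$. Apply Lemma \ref{l:mukai}.
\end{proof}

\begin{proposition}\label{p:ineq}
Let $N=\bigoplus_jN_j$ be a sum of pairwise Hom-orthogonal non-exceptional bricks. Suppose that $h(X,N)>e(N,X)$ for some object $X$. Then this holds for an exceptional $X$ with the following property: for some $j$, the space $\Hom(X,N_j)$ is nonzero and all its nonzero elements are monomorphisms.
\end{proposition}

\begin{proof}
Call $X$ \emph{bad} if $h(X,N)>e(N,X)$. Choose a bad $X$ with $e(N,X)$ minimal, and subject to that with $h(X,N)$ minimal. Let $f\colon X\to N_j$ be nonzero and not an epimorphism, with kernel $K$ and image $I$. Since $\Hom(N,I)=0$, we have
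\[
e(N,X)=e(N,K)+e(N,I),\qquad h(X,N)\le h(K,N)+h(I,N).
\]
If $I$ were not bad, then $e(N,I)>0$ and $K$ would be bad, against minimality. So $I$ is bad and $h(I,N)=h(X,N)$. Thus $K$ is the common kernel of all maps $X\to N$. Dividing $X$ by this common kernel, we may assume that every nonzero map $X\to N_j$ is a monomorphism or an epimorphism.

Choose $B=N_j$ with $h(X,B)>e(B,X)$, and put $V=\Hom(X,B)$. Suppose first that $V$ contains no epimorphism. Then $X$ is a brick, and each nonzero $f\in V$ induces a surjection $\Ext^1(B,X)\to\Ext^1(X,X)$. If $e(X)>0$, Hopf's lemma gives $e(B,X)\ge\dim V$. Hence $X$ is exceptional, as required.

Suppose now that $V$ contains an epimorphism. We show that each nonzero $f\in V$ induces a surjection $\Ext^1(B,X)\to\Ext^1(B,B)$; Hopf's lemma then gives a contradiction. We only need to consider a monomorphism $f$ with cokernel $C\ne0$, and to prove that $\Ext^1(B,C)=0$.

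Let $g\in V$ be any epimorphism and $K$ its kernel. Then $[K]=-[C]$ in $K_0(\AA)$. For every object $T$, the maps $f$ and $g$ give
\[
h(T,X)\le h(T,B),\quad e(T,X)\ge e(T,B),\quad h(B,T)\le h(X,T),\quad e(B,T)\ge e(X,T).
\]
Hence $\chi(T,K)\le0$ and $\chi(C,T)\le0$ for all $T$. It follows that $\chi(C,K)=\chi(K,C)=0$. As $B$ is a brick, $\Hom(C,K)=0$, and so $\Ext^1(C,K)=0$.

Suppose that a map $K\to C$ has image $R\ne0$ and kernel $K'$. Then $R$ is rigid by \eqref{eq:onto}, and
\[
\chi(C/R,K')=\chi(C,K)-\chi(C,R)-\chi(R,K)+\chi(R,R)>0.
\]
This contradicts $\Hom(C,K)=0$. Therefore $\Hom(K,C)=0=\Ext^1(K,C)$.

Every epimorphism in $V$ thus induces a bijection $\Ext^1(B,C)\to\Ext^1(X,C)$. Every monomorphism induces a surjection, hence also a bijection. Since $\dim V\ge2$ and $k$ is algebraically closed, these spaces are zero.
\end{proof}

\section{Categories without exceptional objects}\label{s:noexc}

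In this section $\AA$ has no exceptional objects, and hence no nonzero rigid objects. Call $Z$ \emph{null} if $(Z,-)=0$.

\begin{lemma}\label{l:nonpositive}
Every object has a finite filtration by bricks, and $(X,Y)\le0$ for all $X,Y$. If $Z$ is null and one of $X,Z$ is a brick, then
\begin{equation}\label{eq:dual}
h(Z,X)=e(X,Z),\qquad h(X,Z)=e(Z,X).
\end{equation}
A null brick $Z$ with $\chi(Z',Z)=0$ for all $Z'\subseteq Z$ is simple.
\end{lemma}

\begin{proof}
If $X$ is not a sum of bricks, Lemmas \ref{l:redundant} and \ref{l:mukai} write it as an extension of two objects with smaller $e$. This gives the filtration. By Proposition \ref{p:ineq} and its dual, $h(X,Y)\le e(Y,X)$ whenever $X$ or $Y$ is a brick. This gives non-positivity and \eqref{eq:dual}. Finally, for $0\ne Z'\subseteq Z$ we obtain $h(Z,Z')=e(Z',Z)=h(Z',Z)>0$, so $Z'=Z$.
\end{proof}

The construction of a curve from a twist functor below follows the pattern of \cite{vR16} and \cite{Po}.

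\begin{proposition}\label{p:curve}
If there is a null brick $S$ with $\chi(-,S)\ne0$, then $\AA$ has a wide subcategory derived equivalent to $\coh X$ for a curve $X$.
\end{proposition}

\begin{proof}
\emph{Step 1: a heart with a rank function.} The conclusion is self-dual, so we may assume Lemma \ref{l:torsion}(i) for $S$. If $\Hom(S,X')=0$, then $\Ext^1(X',\GG(S))=0$ by \eqref{eq:dual}. So each object is the direct sum of such an $X'$ and of some $Y\in\GG(S)$.

The kernel of a nonzero map $Y\to S$ has a shorter filtration by quotients of $S$. Hence $Y$ has a subobject $Y_1\in\GG(S)$ with $\Hom(Y_1,S)=0$ and $Y/Y_1\in\langle S\rangle$. It is a direct summand, since $\Ext^1(S,Y_1)=0$. The objects $Y_1\in\GG(S)$ with $\Hom(Y_1,S)=0$ therefore form the torsion class of a split torsion pair.

Shift this class by $[-1]$. In the resulting heart $\HH$, every indecomposable $X\notin\langle S\rangle$ satisfies
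\[
\Hom(S,X)=0=\Ext^1(X,S).
\]
So $S$ is simple in $\HH$, and the \emph{rank} $r=\chi(-,S)$ is non-negative on $\HH$. The objects of rank zero form the Serre subcategory $\langle S\rangle\times S^\perp$.

\emph{Step 2: a line bundle.} Choose $L_0$ of least positive rank. Among its subquotients of positive rank, choose $L$ with $-(L_0,L)$ minimal. By Lemma \ref{l:nonpositive} we may take $L$ to be a brick.

Let $Z=A/A'$ be a subquotient of $L$ of rank zero. Either $A$ and $A'$ have positive rank, or $L/A$ has. In both cases minimality gives $(L_0,Z)=0$. By non-positivity, $(X,Z)=0$ for all $X\in\SS(L)$.

Note that $S$ is a quotient of $L$. We replace $\HH$ by $\langle L,S\rangle\subseteq\SS(L)$. All objects of rank zero are now null.

\emph{Step 3: the coordinate ring.} By \eqref{eq:onto} and \eqref{eq:dual}, the composition pairings with values in $\Ext^1(S,S)=k$ are perfect. Thus $S$ is $1$-spherical, and its twist functor $\sigma$ is an autoequivalence of $\Db\HH$ \cite{ST}. It fixes $S$, and the natural map $t\colon\mathrm{id}\to\sigma$ is invertible on $S^\perp$. For an indecomposable $X\notin\langle S\rangle$, the map $t_X$ is the universal extension
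\[
0\to X\to\sigma X\to S^{r(X)}\to0,
\]
and $\sigma^{-1}X$ is the kernel of the universal map $X\to S^{r(X)}$. So $\sigma$ preserves $\HH$ and $r$. Put $L(n)=\sigma^nL$ and
\[
D=\varinjlim\Hom(L,L(n)),\qquad M=\varinjlim\Ext^1(L,L(n)).
\]
Since $t$ induces zero on $\Hom^*(S,L(n))$, these are the endomorphisms of $L$ of degrees $0$ and $1$ in the Verdier quotient $\Db\HH/\Db\langle S\rangle$. The transition maps are injective for $D$ and surjective for $M$, and $\chi(L,L(n))=\chi(L,L)+nr(L)^2$. So $M$ is finite-dimensional, while $D$ is infinite-dimensional and has a filtration of linear growth.

A nonzero map $a\colon L\to L(n)$ has an image of positive rank. Otherwise the image would lie in $S^\perp$, so it would be a subobject of $L$ as well as a quotient, which is impossible for the brick $L$. By minimality of $r(L)$, the kernel and cokernel of $a$ have rank zero. Hence $D$ is a domain. A domain of Gelfand--Kirillov dimension at most one over $k$ is commutative, by \cite{SW} and Tsen's theorem. The graded ring $R=\bigoplus_{n\ge0}\Hom(L,L(n))$ is the Rees ring of $D$, so it is a commutative domain too.

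We claim that $M=0$. Choose a nonzero $a\colon L\to L(n)$ annihilating $M$, and let $C$ be its cokernel. As $L(n)$ is a brick, $\Hom(C,L(n))=0$. By \eqref{eq:dual} and \eqref{eq:onto}, $\Ext^1(L(-j),C)=0$ for all $j\ge0$. So $a$ acts surjectively on $M$, which proves the claim.

\emph{Step 4: objects of rank zero.} By \cite{Ke}, the Verdier quotient is now a full subcategory of the perfect complexes over $D$. It contains $S^\perp$ as a full subcategory, consisting of complexes with finite-dimensional cohomology. Locally on $\operatorname{Spec}D$, such a complex consists of free modules whose ranks have alternating sum zero. Hence $\chi$ vanishes on $S^\perp$, and so on all objects of rank zero.

By Lemma \ref{l:nonpositive}, bricks of rank zero are simple, and non-isomorphic ones are orthogonal. The objects of rank zero thus have finite length.

Suppose that such a simple $Y$ has $\Hom(Y,L)\ne0$. Then $\Hom(L,Y)=0$, so $\chi(Y,L/Z)=\chi(Y,L)>0$ for all $Z\subseteq L$ in $\langle Y\rangle$. Therefore Lemma \ref{l:torsion}(i) fails for $Y$, and (ii) holds. That is, every $X$ has a subobject $X_1$ with $X/X_1\in\langle Y\rangle$ and $\Hom(X_1,Y)=0$. By \eqref{eq:dual}, $X_1$ is a direct summand.

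These categories $\langle Y\rangle$ together form the torsion-free class of a split torsion pair. We shift them by $[1]$, which does not affect $S$, $L$, $\sigma$ or $R$. We may now assume that $\Hom(Z,L)=0=\Ext^1(L,Z)$ for all $Z$ of rank zero. As $L$ and $S$ generate, each simple object of rank zero is a quotient of every $L(n)$.

\emph{Step 5: ampleness.} A nonzero subobject $L'\subseteq L$ has positive rank, so $L/L'$ has finite length. Hence $L$ is noetherian, and so is every object of $\HH=\SS(L)$. For large $m$ we have $h(L(-m),L)>h(L(-m),L/L')$. So $L'$ contains $L(-m)$, with a quotient of rank zero. Since $M=0$, we get $\Ext^1(L(-n),L')=0$ for $n\gg0$. It follows that $\Ext^1(L(-n),X)=0$ for all $X$ and $n\gg0$.

Every nonzero object has a simple quotient, necessarily of rank zero. Maps from $L(-n)$ to this quotient lift when $n\gg0$. By noetherianity, every object is therefore a quotient of a finite sum of objects $L(-dn)$ with $n>0$, for any fixed $d\ge1$.

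Thus $\sigma^d$ is ample in the sense of Artin and Zhang. By \cite[Theorem 4.5]{AZ}, the Veronese ring $R^{(d)}$ is noetherian and $\HH\simeq\qgr R^{(d)}$. Choose $d$ such that $R^{(d)}$ is generated in degree one. Then $\HH\simeq\coh X$, where $X=\operatorname{Proj}R$ is integral and projective of dimension one. It is smooth because $\HH$ is hereditary.
\end{proof}

\begin{theorem}\label{t:noexc}
A connected, finitely generated hereditary category without exceptional objects is a length category or is derived equivalent to $\coh X$ for a curve $X$.
\end{theorem}

\begin{proof}
Let $\AA=\langle G\rangle$. The function $-(G,-)$ is additive and non-negative. If it is positive on all nonzero objects, it bounds lengths. Otherwise it vanishes on a brick $S$. This brick is null, since $\AA=\SS(G)$.

If $\chi(-,S)=0$, then $S$ is simple. By Lemma \ref{l:torsion} and \eqref{eq:dual}, every object is the sum of an object of $\langle S\rangle$ and an object orthogonal to $S$. So $\AA=\langle S\rangle$.

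Otherwise Proposition \ref{p:curve} gives a saturated subcategory $\BB$. Neither $\BB$ nor $\BB^\perp$ has nonzero projectives. So $\BB={}^\perp(\BB^\perp)$ is Serre by Lemma \ref{l:adjoint}, and $\AA=\BB$ by Lemma \ref{l:factor}.
\end{proof}

\section{Finitely generated categories}\label{s:fg}

In this section $\AA$ is finitely generated. Most of the work goes into the following statement.

\begin{proposition}\label{p:access}
There is an exceptional subcategory $\EE$ such that $\EE^\perp$ has no exceptional objects.
\end{proposition}

\subsection{Frames}
A \emph{frame} is a pair $(\TT,N)$, where $\TT$ is an exceptional subcategory, $N\in\TT^\perp$, and $\AA=\SS(\TT,N)$. A generator $G$ gives the frame $(0,G)$. Let $p$ be the least value of $e(N)$ over all frames, and call a frame \emph{minimal} if it attains $p$. For a minimal frame,
\begin{equation}\label{eq:min}
N'\in\TT^\perp\ \text{ and }\ N\in\SS(N')\quad\Longrightarrow\quad e(N')\ge p.
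\end{equation}
Call $N$ \emph{reduced} if it is a sum of pairwise orthogonal non-exceptional bricks. We allow $N=0$.

\begin{lemma}\label{l:reduced}
Let $(\TT,N)$ be minimal, with $N$ not reduced. Then there is an exceptional $I\in\TT^\perp$ which is a subobject and a quotient of $N$, with $\Ext^1(I,N)=0=\Ext^1(N,I)$.
\end{lemma}

\begin{proof}
By \eqref{eq:min} and Lemma \ref{l:mukai}(2), complementary summands of $N$ have no extensions. So an exceptional summand will do. If there is none, $N$ has a nonzero endomorphism of square zero, and we apply Lemma \ref{l:redundant} and \eqref{eq:min}.
\end{proof}

Call an exceptional subcategory $\EE\subseteq\TT^\perp$ \emph{harmless} if $\Hom^2(N,N_\EE)=0$. There are two basic cases.
\begin{itemize}
\item $\EE=\langle E\rangle$, with $E$ exceptional and $\Ext^1(E,N)=0$ or $\Ext^1(N,E)=0$.
\item $\EE$ has no nonzero injectives, so that $N_\EE\in\EE$.
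\end{itemize}

\begin{lemma}\label{l:project}
Let $(\TT,N)$ be minimal and $\EE$ harmless. Then there is an exceptional subcategory $\EE'$ with $\EE\subseteq\EE'\subseteq\TT^\perp$ and the following properties. The projection $N'$ of $N$ to $\EE'^\perp$ is a reduced object of $\AA$, the pair $(\langle\TT,\EE'\rangle,N')$ is a frame, and $\Ext^1(N,N)\to\Ext^1(N',N')$ is bijective.
\end{lemma}

\begin{proof}
Write the projection to $\EE^\perp$ as $\pi N=N'\oplus P[1]$. The kernel of $N\to N'$ is a quotient of an object of $\EE$, so $(\langle\TT,\EE\rangle,N')$ is a frame. As $\EE$ is harmless, the map
\[
\Ext^1(N,N)\to\Hom^1(\pi N,\pi N)=\Ext^1(N',N')\oplus\Hom(P,N')
\]
is surjective. By minimality it is bijective and $\Hom(P,N')=0$. After adding $P$ to $\EE$, we have $\pi N=N'$.

If $N'$ is not reduced, repeat this for the new frame and $\langle I\rangle$, with $I$ as in Lemma \ref{l:reduced}. The space $\Hom^*(N',N'_{\langle I\rangle})$ is concentrated in degree zero. So the projection is surjective on $\End N'$, and it kills the maps factoring through $I$. Thus $\dim\End N'$ drops, and the process stops.
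\end{proof}

Taking $\EE=0$, we see that minimal frames with $N$ reduced exist. Call such a frame \emph{good} if the number $m\le p$ of summands of $N=\bigoplus_{j=1}^mN_j$ is as large as possible. We consider two further conditions, with subobjects and quotients taken in $\TT^\perp$.
\begin{enumerate}
\item[(a)] No nonzero subobject $F$ of $N$ has $\Ext^1(N,F)=0$.
\item[(b)] No nonzero quotient $F$ of $N$ has $\Ext^1(F,N)=0$.
\end{enumerate}
Both conditions persist when we enlarge $\TT$ and keep $N$.

\begin{lemma}\label{l:harmless}
Let $(\TT,N)$ be good and $\EE$ harmless. Then (a) implies $\Hom(\EE,N)=0$, and (b) implies $\Hom(N,\EE)=0$.
\end{lemma}

\begin{proof}
Take $\EE'$ and $N'$ as in Lemma \ref{l:project}. The map $k^m=\End N\to\End N'$ is injective, because each $N_j$ has self-extensions and these survive. By maximality of $m$ it is bijective. Hence $\Hom^*(N,N_{\EE'})=0$.

Every map from $\EE$ to $N$ factors through $H^0N_{\EE'}\to N$. The image $F$ of the latter map has $\Ext^1(N,F)=0$. This proves the first claim.

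Let $N^{\EE'}$ be the image of $N$ under the left adjoint to $\EE'$. Then
\[
\Hom^*(N^{\EE'},N)=\Hom^*(N^{\EE'},N_{\EE'})=\Hom^*(N,N_{\EE'})=0,
\]
and the second claim follows dually.
\end{proof}

\begin{lemma}\label{l:best}
There is a good frame satisfying (a) and (b), such that $\TT^\perp$ is generated by finitely many subobjects of $N$.
\end{lemma}

\begin{proof}
Start with a good frame, and put $\NN=N^\perp\cap\TT^\perp$. Let $A$ be the sum of the generators from Lemma \ref{l:generate}. By \eqref{eq:onto}, $\Ext^1(A,-)$ vanishes on $\NN$. So $h(A,-)$ is additive on $\NN$ and positive on its nonzero objects, and $\NN$ is a length category.

A subobject $F\subseteq N$ with $\Ext^1(N,F)=0$ is rigid. It has no summand $N_j$, so it lies in $\NN$. Such subobjects are closed under sums, and $h(A,F)\le h(A,N)$. So there is a largest one, again called $F$.

Let $\EE$ be the Serre subcategory of $\NN$ generated by $F$. It has finitely many simple objects, so it is exceptional by Lemma \ref{l:generate}. We have $H^0N_\EE=F$. The projection $N'$ of $N$ to $\EE^\perp$ therefore lies in $\AA$, and there is an exact sequence
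\[
0\to N/F\to N'\to J\to0,\qquad J\in\EE.
\]
Since $\EE\subseteq N^\perp$, the projection is bijective on $\Hom^*(N,N)$. So $(\langle\TT,\EE\rangle,N')$ is a good frame.

This frame satisfies (a). Indeed, a subobject $F'$ violating (a) lies in $\NN\cap\EE^\perp$. The kernel of $F'\to J$ lies in $\NN$ and is a subobject of $N/F$, so it vanishes by maximality of $F$. Then $F'\in\EE\cap\EE^\perp=0$.

So assume (a), and take the projective $P$ from Lemma \ref{l:generate}. By Lemma \ref{l:harmless}, $\Hom(P,N)=0$. After adding $P$ to $\TT$, the category $\TT^\perp$ is generated by finitely many subobjects of $N$.

It is then also generated by finitely many quotients of $N$. Dually to the above, there is a largest quotient $F$ of $N$ with $\Ext^1(F,N)=0$, it is rigid, and $N\in F^\perp$. Adding $F$ to $\TT$ achieves (b). Finally, we remove a projective once more as in the previous paragraph.
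\end{proof}

\subsection{Positivity}
Fix a frame as in Lemma \ref{l:best}, and work in $\WW=\TT^\perp$. Lemma \ref{l:harmless} gives, for rigid $R$,
\begin{equation}\label{eq:rigid}
\Ext^1(R,N)=0\Rightarrow\Hom(R,N)=0,\qquad \Ext^1(N,R)=0\Rightarrow\Hom(N,R)=0.
\end{equation}
Consequently, for $Y\subseteq N$,
\begin{equation}\label{eq:nored}
Y\in\SS(N/Y)\ \text{ and }\ \Hom(Y,N/Y)=0\quad\Longrightarrow\quad Y=0.
\end{equation}
Indeed, Lemma \ref{l:mukai} and \eqref{eq:min} give $e(Y)=e(Y,N/Y)=0$, so $Y$ is rigid with $\Ext^1(Y,N)=0$.

\begin{lemma}\label{l:positive}
For all $X\in\WW$ we have $h(X,N)\le e(N,X)$ and $h(N,X)\le e(X,N)$.
\end{lemma}

\begin{proof}
The properties that we use are self-dual, so it suffices to prove the first inequality. Suppose that it fails. Take an exceptional $X\subset N_1$ as in Proposition \ref{p:ineq}, and put
\[
h=h(X,N),\qquad a=e(N,X),\qquad b=e(X,N).
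\]
Then $\Hom(N,X)=0$. We have $h>a\ge1$ by (a), and $b\ge1$ by \eqref{eq:rigid}.

Let $Y'$ be the trace of $X$ in $N^-=\bigoplus_{j>1}N_j$. A nonzero map $Y'\to N_1$ would give a nonzero composition $X\to Y'\to N_1$, hence an embedding of $X$ in $N^-$. Since $N_1$ and $N^-$ are orthogonal, \eqref{eq:onto} would give $b=0$. So $\Hom(Y',N/Y')=0$, and $Y'=0$ by \eqref{eq:nored}. Thus every nonzero map $X\to N$ is a monomorphism.

Let $Y$ be the trace of $X$ in $N$, and $C=N/Y$. Then $\Hom(Y,C)=0$ and $e(X,C)=b$.

\emph{Case 1: $X$ is not a summand of $Y$.} Then $\Hom(Y,X)=0$, so $e(C,X)\le a$. Each nonzero map $X\to Y$ induces a surjection $\Ext^1(Y,C)\to\Ext^1(X,C)$. Hopf's lemma gives $e(Y,C)\ge h+b-1$. By Lemma \ref{l:mukai}(1),
\[
e(C\oplus X)\le p-(h+b-1)+b+a\le p.
\]
As $b\ge1$, there is a non-split extension of $X$ by $C$. By Lemma \ref{l:mukai}(2), it contradicts \eqref{eq:min}.

\emph{Case 2: $X$ is a summand of $Y$.} Write $Y=X^c\oplus Y_1$, where $X$ is not a summand of $Y_1$. Then $\Hom(Y_1,X)=0$, so $Y_1=0$ by \eqref{eq:nored}, and $c=h$. Put $N'=N/X^{h-1}$. Then $X\subseteq N'$, so $N\in\SS(N')$. Lemma \ref{l:mukai} gives
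\[
e(N')\le p+(h-1)(1-b)\le p,
\]
so $(\TT,N')$ is minimal. Moreover,
\[
\chi(N',N')=\chi(N,N)+(h-1)(a+b-1)>\chi(N,N),
\]
so $\dim\End N'>m$. By maximality of $m$, the object $N'$ is not reduced. Lemma \ref{l:reduced} gives an exceptional quotient $I$ of $N'$ with $\Ext^1(N',I)=0$. Then $\Ext^1(X,I)=0$, and hence $\Ext^1(N,I)=0$. This contradicts \eqref{eq:rigid}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:access}]
It suffices to bound the length of exceptional sequences in $\WW$. By Lemma \ref{l:positive}, the additive function $\ell=-(N,-)$ is non-negative on $\WW$. If $\ell(Z)=0$, both inequalities of that lemma are equalities for $Z$.

Let $E\in\WW$ be exceptional. We claim that every $Z\in\SS(E)$ with $\ell(Z)=0$ is orthogonal to $N$. Suppose that $\Hom(Z,N)\ne0$. Passing to a summand of an image, we may assume that $Z$ is an indecomposable subobject of some $N_j$. By Lemma \ref{l:generate}, $Z$ lies in a connected exceptional subcategory $\EE$. By Lemma \ref{l:harmless}, $\EE$ is not harmless, so it has a nonzero injective. By Lemma \ref{l:factor}, $Z$ then has an exceptional subobject $R$. Now $\ell(R)=0$ gives $e(R,N)=h(N,R)=0$, contradicting \eqref{eq:rigid}. Dually $\Hom(N,Z)=0$, and the claim follows.

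Let $A_i\subseteq N$ be finitely many subobjects generating $\WW$. Put $A=\bigoplus A_i$ and $B=\bigoplus N/A_i$. On objects orthogonal to $N$, the functions $h(A,-)$ and $h(-,B)$ are additive, and positive on nonzero objects. So every $Z$ as in the claim has finite length. Moreover, every $X\in\SS(E)$ has a largest subobject and a largest quotient with $\ell=0$, as their lengths are bounded by $h(A,X)$ and $h(X,B)$. Induction on $\ell(X)$ shows that $X$ has finite length.

Consider the simple objects which occur as composition factors of exceptional objects. They are all subquotients of $N$, so at most $\ell(N)$ of them have $\ell>0$. A direct sum of distinct ones with $\ell=0$ is a quotient of $A$ and a subobject of $B$, so there are at most $h(A,B)$ of those. The classes of an exceptional sequence are linearly independent in $K_0(\WW)$, and they lie in the span of these simple objects. So its length is at most $\ell(N)+h(A,B)$.
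\end{proof}

\subsection{The finitely generated pieces}

\begin{theorem}\label{t:fg}
Let $\AA$ be connected and finitely generated. Then $\AA$ is a length category, or else it is saturated, has no nonzero projectives, and is derived equivalent to a finite acyclic quiver or to a weighted projective curve.
\end{theorem}

\begin{proof}
Take $\EE$ as in Proposition \ref{p:access}. If $\EE=\AA$, use Lemma \ref{l:factor}(2) and (P6). Otherwise $\EE^\perp$ is nonzero and finitely generated, and it has no nonzero projectives. So the projection $\pi\colon\AA\to\EE^\perp$ is exact and $\EE$ is Serre. Theorem \ref{t:noexc} applies to the finitely many blocks of $\EE^\perp$.

Suppose that some block $\XX$ is derived equivalent to a curve. The Serre subcategory $\pi^{-1}\XX$ has a semiorthogonal decomposition into $\XX$ and $\EE$. So it is saturated, with Euler form of finite rank. Let $\BB$ be its block containing $\XX$. If $\BB$ had a nonzero projective, it would have a projective generator, which $\pi$ would send to a nonzero projective of $\XX$. Hence $\AA=\BB$ by Lemma \ref{l:factor}(1), and (P6) applies.

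Suppose finally that $\EE^\perp$ is a length category. No block of $\EE$ is a direct factor of $\AA$, so $\EE$ is a length category by Lemma \ref{l:factor}. The adjoints show that every $X\in\AA$ has a largest subobject and a largest quotient in $\EE$. Induction on the length of $\pi X$ shows that $X$ has finite length.
\end{proof}

\section{Quiver systems}\label{s:systems}

\subsection{Substitutions}
Let $Q$ be a finite quiver, and let $Q^\circ$ be $Q$ without its loops. For $S\in\nilp Q$, let $\lambda(S)$ be the number of loops at the vertices in the support of $S$. We call a brick $S$ \emph{firm} if $e(S)=\lambda(S)$. Simple objects are firm.

\begin{lemma}\label{l:firm}
We have $e(S)\ge\lambda(S)$ for all $S\in\nilp Q$. A vector $d$ is the dimension vector of a firm brick if and only if
\begin{enumerate}
\item $d$ is a real Schur root of $Q^\circ$ whose support in $Q^\circ$ is acyclic, and
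\item $d_i\le1$ at every vertex $i$ carrying a loop.
\end{enumerate}
There is then only one brick of dimension vector $d$ in $\nilp Q$.
\end{lemma}

\begin{proof}
In the space of all representations of dimension vector $d$, the orbit of $S$ has codimension $e(S)$. It lies in the linear subspace $V$ on which all loops have trace zero, and $V$ has codimension $\lambda(S)$. This gives the inequality.

If equality holds, the orbit is dense in $V$, so every point of $V$ is nilpotent. This forces (2) and the acyclicity in (1). Then $V$ is the representation space of $Q^\circ$, and it contains a brick with dense orbit. The converse is clear. Any other brick in $V$ has an orbit of the same dimension, hence the same orbit.
\end{proof}

\begin{definition}\label{d:substitution}
A \emph{substitution} $Q\to Q'$ assigns to each vertex $i$ of $Q$ a dimension vector $d_i$ for $Q'$, such that the $d_i$ belong to pairwise Hom-orthogonal firm bricks $S_i$, and $e(S_i,S_j)$ is the number of arrows $i\to j$ in $Q$.
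\end{definition}

This is a combinatorial notion. The $S_i$ are general representations of $Q'^\circ$. Schur roots and generic Hom-dimensions are computed by Schofield's algorithm \cite{Sc}, which does not depend on the field \cite{CB}. For acyclic quivers, substitutions are closely related to the morphisms of generalized Cartan lattices of Hubery and Krause \cite{HK}.

By (P3), a substitution is realized by a wide embedding $\nilp Q\simeq\langle S_i\rangle_i\subseteq\nilp Q'$. This embedding is not unique, but it takes firm bricks to firm bricks. Indeed, let $S\in\nilp Q$ be firm. If $S_i$ and $S_j$ with $i\ne j$ share a vertex carrying a loop, then they have extensions in both directions. So $i$ and $j$ do not both lie in the support of $S$. The number of loops of $Q'$ in the support of $S$ is therefore $\sum_ie(S_i)=\lambda(S)=e(S)$, where the sum runs over the support of $S$ in $Q$.

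Hence substitutions can be composed, as integer matrices.

\begin{definition}
A \emph{quiver system} $\fQ=(Q_t)_{t\in T}$ is a functor from a directed preordered set $T$ to the category of finite quivers and substitutions. A \emph{realization} of $\fQ$ is a hereditary category which is a directed union of wide subcategories $\BB_t\simeq\nilp Q_t$, whose inclusions induce the given substitutions on simple objects. A system is \emph{cofinal} in another if it is obtained from it by restriction along a cofinal order-preserving map.
\end{definition}

\subsection{Existence and uniqueness of realizations}
The next lemma is a classical compactness argument; compare \cite{HM}.

\begin{lemma}\label{l:compact}
Let $(G_i)$ be a directed inverse system of linear algebraic groups over $k$. Let $(X_i)$ be an inverse system of nonempty sets, on which the $G_i$ act compatibly, transitively and with closed stabilizers. Then $\varprojlim X_i\ne\emptyset$.
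\end{lemma}

\begin{proof}
Consider the subsystems $(H_i,Y_i)$ in which $H_i\subseteq G_i$ is a closed subgroup and $Y_i\subseteq X_i$ is an $H_i$-orbit. Closed subgroups satisfy the descending chain condition, and nested orbits of one group coincide. So Zorn's lemma gives a minimal subsystem. For the same reasons, the images of $(H_j,Y_j)$ in $(H_i,Y_i)$ stabilize for large $j$. The stable images form a subsystem, so all transition maps of the minimal subsystem are surjective.

Fix $i$ and $y\in Y_i$. For $j\ge i$, the fibre of $Y_j$ over $y$ is an orbit of the preimage in $H_j$ of the stabilizer of $y$. These pairs, and their images at the other indices, form a subsystem. By minimality, $Y_i=\{y\}$.
\end{proof}

\begin{proposition}\label{p:realize}
Every quiver system $\fQ$ has a realization, which is unique up to equivalence. We denote it by $\rep\fQ$.
\end{proposition}

\begin{proof}
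For $u=(t,n)$ with $t\in T$ and $n\ge1$, let $\BB_u\subseteq\nilp Q_t$ consist of the objects of Loewy length at most $n$. Let $P_u$ be its basic projective generator, with summands labelled by the vertices of $Q_t$. Thus $\BB_u\simeq\fmod\End P_u$.

Let $\Sigma$ be a finite set of such pairs, and choose $s\in T$ above all their first coordinates. For $u=(t,n)\in\Sigma$, the substitution $Q_t\to Q_s$ determines a labelled family of firm bricks in $\nilp Q_s$. It therefore determines the labelled summands of $P_u$ as objects of $\nilp Q_s$, up to isomorphism. Let $\RR_\Sigma$ be the linear category formed by these objects, for $u\in\Sigma$.

Up to an isomorphism fixing the objects, $\RR_\Sigma$ does not depend on $s$. Indeed, any embedding realizing $Q_s\to Q_{s'}$ carries the firm bricks attached to $Q_t\to Q_s$ to those attached to $Q_t\to Q_{s'}$, by the uniqueness in Lemma \ref{l:firm}.

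Fix vector spaces of the dimensions of all these Hom-spaces. Let $X_\Sigma$ be the set of composition laws on the spaces indexed by $\Sigma$ which give a category isomorphic to $\RR_\Sigma$. A product of general linear groups acts transitively on $X_\Sigma$. By Lemma \ref{l:compact}, there is a linear category $\RR$ whose restriction to each $\Sigma$ is isomorphic to $\RR_\Sigma$.

If $\RR'$ is another such category, the isomorphisms $\RR|_\Sigma\to\RR'|_\Sigma$ fixing the objects form a torsor under a linear algebraic group. Lemma \ref{l:compact} gives $\RR\cong\RR'$.

It remains to pass from $\RR$ to an abelian category. Write $(t,n)\le(t',n')$ if $t\le t'$ and $P_{(t,n)}$ has Loewy length at most $n'$ in $\nilp Q_{t'}$. This is a directed preorder. For $u\le v$, computed inside any large $\nilp Q_s$, the inclusion $\BB_u\subseteq\BB_v$ is the functor
\[
-\otimes_{\End P_u}\Hom(P_v,P_u)\colon\ \fmod\End P_u\to\fmod\End P_v.
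\]
For $u\le v\le w$, composition gives an isomorphism
\[
\Hom(P_v,P_u)\otimes_{\End P_v}\Hom(P_w,P_v)\to\Hom(P_w,P_u).
\]
Each of these statements involves finitely many objects, so it holds in $\RR$. Thus $\RR$ defines a coherent system of exact fully faithful functors. Let $\AA(\RR)$ be its $2$-colimit.

The uniqueness above, applied to the system with the single term $Q_t$, shows that the union over $n$ of the $\fmod\End P_{(t,n)}$ is equivalent to $\nilp Q_t$. The inclusions between these unions are wide and induce the given substitutions, since this can be checked on finitely many objects at a time. So $\AA(\RR)$ is a realization.

Conversely, in any realization $\AA$, the summands of the $P_u$ form a category $\RR'$ as above. Then $\AA\simeq\AA(\RR')\simeq\AA(\RR)$.
\end{proof}

\subsection{Categories of quiver type}
Let $\AA$ be of quiver type. By (P3), each finitely generated wide subcategory $\BB$ has the form $\nilp Q_\BB$. We call $\BB$ a \emph{chart} if its simple objects are firm in every finitely generated wide subcategory containing $\BB$. An inclusion of charts induces a substitution.

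\begin{lemma}\label{l:charts}
Every finitely generated wide subcategory $\BB$ is contained in a chart.
\end{lemma}

\begin{proof}
Call a finitely generated $\BB'\supseteq\BB$ a \emph{refinement} if each simple object of $\BB'$ is a composition factor, in $\BB'$, of an object of $\BB$. Choose a refinement $\BB'$ whose quiver has the least number of loops.

Let $\BB''\supseteq\BB'$ be finitely generated. The Serre closure of $\BB'$ in $\BB''$ is again a refinement of $\BB$. Its number of loops is at most
\[
\sum_S\lambda_{\BB''}(S)\le\sum_Se(S),
\]
where $S$ runs over the simple objects of $\BB'$. The right-hand side is the number of loops of $Q_{\BB'}$. By minimality we have equality, so each $S$ is firm in $\BB''$.
\end{proof}

\begin{theorem}\label{t:systems}
The hereditary categories of quiver type are, up to equivalence, exactly the categories $\rep\fQ$. We have $\rep\fQ\simeq\rep\fQ'$ if and only if $\fQ$ and $\fQ'$ are cofinal in a common quiver system.
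\end{theorem}

\begin{proof}
A wide subcategory of a length category is a length category, so $\rep\fQ$ is of quiver type. Conversely, let $\AA$ be of quiver type. By Lemma \ref{l:charts}, its charts form a quiver system $\fQ(\AA)$ of which $\AA$ is a realization. So $\AA\simeq\rep\fQ(\AA)$.

If $\fQ$ is cofinal in $\fQ''$, then $\rep\fQ''$ realizes $\fQ$, so $\rep\fQ\simeq\rep\fQ''$. For the converse, it suffices to show that $\fQ$ is cofinal in $\fQ(\rep\fQ)$, that is, that each $\BB_t$ is a chart.

Let $\BB_t\subseteq\BB\subseteq\BB_s$ with $\BB$ finitely generated, and let $S$ be simple in $\BB_t$. Let $Y$ run over the distinct composition factors of $S$ in $\BB$. Then
\[
e(S)=\lambda_{\BB_s}(S)\le\sum_Y\lambda_{\BB_s}(Y)\le\sum_Ye(Y)=\lambda_\BB(S)\le e(S).
\]
So $S$ is firm in $\BB$.
\end{proof}

\section{Parabolic sheaves}\label{s:parabolic}

Let $X$ be a curve and $\LL=(\LL_x)_{x\in X}$ a family of linearly ordered sets. Adjoin a least element $0$ to $\LL_x$, and order $W_x=\bZ\times(\{0\}\sqcup\LL_x)$ lexicographically. Let $W$ be the poset of families $(w_x)$ with $w_x\in W_x$ and $w_x=(0,0)$ for almost all $x$. The divisors on $X$ act on $W$ by translation.

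A \emph{parabolic sheaf} is a functor $E\colon W\to\coh X$ together with isomorphisms $E_{w+D}\cong E_w(D)$ which are natural in $w$ and additive in the divisor $D$. For effective $D$, they must identify $E_w\to E_{w+D}$ with the canonical map.

For a finite set $F\subseteq\bigsqcup_x\LL_x$, let $w_F$ be obtained from $w$ by rounding each second coordinate down to an element of $F\cup\{0\}$. Let $\coh(X,F)$ consist of the parabolic sheaves for which all maps $E_{w_F}\to E_w$ are invertible. We define
\[
\coh(X,\LL)=\bigcup_F\coh(X,F).
\]

We recall some standard facts on weighted curves; see \cite{BV,GL} and \cite{El}.
\begin{enumerate}
\item[(W1)] The category $\coh(X,F)$ is that of coherent sheaves on the weighted projective curve with weight $1+|F\cap\LL_x|$ at $x$. The category perpendicular to a set of simple sheaves, which omits at least one simple sheaf at each point, is again a weighted curve. Its embedding is wide and preserves ranks. We call this a \emph{reduction of weights}. The inclusions $\coh(X,F')\subseteq\coh(X,F)$ are reductions of weights. Every reduction to an unweighted curve becomes $\coh X=\coh(X,\emptyset)\subseteq\coh(X,F)$ after a shift of the parabolic indices.
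\item[(W2)] If the Euler form of a weighted curve has rank greater than $10$, the canonical sheaf has nonzero degree. The $\tau$-periodic indecomposable sheaves are then the torsion ones. By Riemann--Roch, for a nonzero bundle $V$ and a nonzero sheaf $Y$ there is an $n\ne0$ with $\Hom(\tau^nV,Y)\ne0$.
\item[(W3)] Euclidean quivers are derived equivalent to weighted projective lines.
\end{enumerate}
By (W1), $\coh(X,\LL)$ is a hereditary category.

\begin{proposition}\label{p:parabolic}
Let $\AA$ be connected, not finitely generated, and not of quiver type. Then $\AA$ is derived equivalent to some $\coh(X,\LL)$.
\end{proposition}

\begin{proof}
The connected finitely generated wide subcategories which are not length categories form a directed family with union $\AA$. They are described by the second case of Theorem \ref{t:fg}.

Let $\BB'\subsetneq\BB$ be two members. By Lemma \ref{l:adjoint}, $\KK={}^\perp\BB'\cap\BB$ is a nonzero saturated Serre subcategory of $\BB$. By Lemma \ref{l:factor}, it is the category of representations of a finite acyclic quiver. So $\KK$ is generated by simple exceptional objects of $\BB$, and $\BB'=\KK^\perp\cap\BB$. In particular, the rank of the Euler form increases strictly. Passing to a cofinal family, we may assume that every member has a simple object and an Euler form of rank greater than $10$, and that there is a least member $\BB_0$.

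\emph{The members are weighted curves.} Since $\tau$ is an autoequivalence of $\BB$, the category is not of Dynkin type, and $\tau$ permutes its simple objects. For simple $S$, a nonzero map $S\to\tau^nS$ is therefore invertible. By (P7), $\BB$ is not derived equivalent to a wild quiver. By (W3), it is derived equivalent to a weighted curve.

By (W2), each simple object of $\BB$ is a shift of a torsion sheaf. All indecomposables of a tube are joined by oriented paths of nonzero maps, so they lie in the same shift of $\BB$. Hence these torsion sheaves are simple. It follows that $\Db\BB'\subseteq\Db\BB$ comes from a reduction of weights.

\emph{A global heart.} A heart of $\Db\BB$ which is the category of sheaves on a weighted curve is determined by any non-periodic indecomposable $V$ in it. Indeed, by (W2) its indecomposables are those $Y$ for which $\Hom(\tau^nV,Y)\ne0$ for some $n$, while $\Hom(\tau^nV,Y[-1])=0$ for all $n$.

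Fix a non-periodic indecomposable $V\in\BB_0$. For each $\BB$, it is a shift of a bundle, so it lies in a unique such heart $\HH_\BB$. By uniqueness, $\HH_{\BB'}\subseteq\HH_\BB$ is a reduction of weights whenever $\BB'\subseteq\BB$. By (P2), $\HH=\bigcup\HH_\BB$ is a heart of $\Db\AA$.

\emph{Identification of $\HH$.} Reduce all weights of $\HH_{\BB_0}$ to obtain a wide subcategory $\coh X\subseteq\HH$. The skyscraper sheaf $k_x$ is uniserial in every $\HH_\BB$. So its nonzero proper subobjects in $\HH$, ordered by reverse inclusion, form a linearly ordered set $\LL_x$. Those lying in $\HH_\BB$ form a finite subset $F_\BB\subseteq\bigsqcup_x\LL_x$, and these subsets exhaust the union.

By (W1), there is an equivalence $\Psi_\BB\colon\HH_\BB\to\coh(X,F_\BB)$ together with an isomorphism of its restriction to $\coh X$ with the identity. Such a pair is unique up to a unique isomorphism. To see this, note that every line bundle is a subobject of some $\OO_X(D)$, and that the quotient has a unique subobject of each given length at each point. So the pair is determined on line bundles and the maps between them. Every sheaf has a presentation by sums of line bundles, so the pair is determined everywhere.

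For $\BB'\subseteq\BB$, the functor $\Psi_\BB$ maps $\HH_{\BB'}$ onto $\coh(X,F_{\BB'})$. Indeed, both subcategories are generated by $\coh X$ and the corresponding subobjects of the $k_x$. By uniqueness, the $\Psi_\BB$ glue to an equivalence $\HH\simeq\coh(X,\LL)$.
\end{proof}

\section{Classification}

\begin{theorem}\label{t:main}
Let $\AA$ be a connected Ext-finite hereditary abelian category over an algebraically closed field. Then $\AA$ is derived equivalent to one of the following.
\begin{enumerate}
\item $\coh(X,\LL)$, for a smooth projective curve $X$ and a family $\LL=(\LL_x)_{x\in X}$ of linearly ordered sets.
\item $\rep\fQ$, for a quiver system $\fQ$.
\end{enumerate}
Conversely, all these categories are Ext-finite and hereditary.
\end{theorem}

\begin{proof}
If $\AA$ is of quiver type, it is equivalent to some $\rep\fQ$ by Theorem \ref{t:systems}. Otherwise, if $\AA$ is finitely generated, Theorem \ref{t:fg} shows that it is derived equivalent to a weighted curve or to a single acyclic quiver. The remaining case is Proposition \ref{p:parabolic}. The converse follows from (W1) and Proposition \ref{p:realize}.
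\end{proof}

\begin{example}
The directed categories of type $A_\LL$ from \cite{Ri,vR08} are realizations of systems of linearly oriented quivers $A_n$, in which each vertex is replaced by an interval. The big tubes of \cite{vR12} arise in the same way from oriented cycles.
\end{example}

\begin{example}\label{e:exotic}
Let $Q_0$ be a single vertex. Obtain $Q_{n+1}$ from $Q_n$ by attaching four new leaves to every vertex $i$, two by arrows ending in $i$ and two by arrows starting in $i$. Substitute for $i$ the vector which is $1$ on $i$ and its four new leaves, and $0$ elsewhere. This defines a quiver system $\fQ$. Put $\AA=\rep\fQ$.

Every simple object of $\BB_n$ has length $5$ in $\BB_{n+1}$, so $\AA$ has no simple objects. The substituted vector has defect zero on its star $\widetilde D_4$, so the corresponding brick lies on a cycle of nonzero non-isomorphisms. For $n\ge1$, the simple objects of $\BB_n$ are therefore regular over the wild quiver $Q_{n+1}$. By (P7), any two of them are joined by oriented paths in both directions.

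Every indecomposable of $\BB_n$ has a simple subobject and a simple quotient in $\BB_n$. So any two indecomposables of $\AA$ lie on a common cycle. The degree with respect to a heart cannot decrease along a path, so the only hearts of $\Db\AA$ are the shifts of $\AA$. Thus no hereditary category derived equivalent to $\AA$ has a simple or a directing object. In particular, none is noetherian or has a nonzero projective.
\end{example}

\begin{remark}
Like the classifications in \cite{Ha,vR08}, Theorem \ref{t:main} gives a list which meets every derived equivalence class. Theorem \ref{t:systems} decides when two categories $\rep\fQ$ are equivalent. We do not determine all derived equivalences between members of the list, such as those coming from reflections or from (W3).
\end{remark}

\begin{thebibliography}{99}
\bibitem{AZ} M. Artin and J. J. Zhang, \emph{Noncommutative projective schemes}, Adv. Math. \textbf{109} (1994), 228--287.
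\bibitem{Ba} D. Baer, \emph{Wild hereditary Artin algebras and linear methods}, Manuscripta Math. \textbf{55} (1986), 69--82.
\bibitem{BvR} C. F. Berg and A.-C. van Roosmalen, \emph{Hereditary categories with Serre duality which are generated by preprojectives}, arXiv:1004.1653.
\bibitem{BK} A. I. Bondal and M. M. Kapranov, \emph{Representable functors, Serre functors, and mutations}, Math. USSR-Izv. \textbf{35} (1990), 519--541.
\bibitem{BV} N. Borne and A. Vistoli, \emph{Parabolic sheaves on logarithmic schemes}, Adv. Math. \textbf{231} (2012), 1327--1363.
\bibitem{Br} K. Br\"uning, \emph{Thick subcategories of the derived category of a hereditary algebra}, Homology Homotopy Appl. \textbf{9} (2007), 165--176.
\bibitem{CR} X.-W. Chen and C. M. Ringel, \emph{Hereditary triangulated categories}, arXiv:1606.08279.
\bibitem{CB} W. Crawley-Boevey, \emph{Subrepresentations of general representations of quivers}, Bull. London Math. Soc. \textbf{28} (1996), 363--366.
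\bibitem{El} A. Elagin, \emph{Thick subcategories on weighted projective curves and nilpotent representations of quivers}, arXiv:2407.01207.
\bibitem{EL} A. Elagin and V. A. Lunts, \emph{Thick subcategories on curves}, arXiv:2007.02134.
\bibitem{Ell} G. A. Elliott, \emph{On the classification of inductive limits of sequences of semisimple finite-dimensional algebras}, J. Algebra \textbf{38} (1976), 29--44.
\bibitem{GL} W. Geigle and H. Lenzing, \emph{Perpendicular categories with applications to representations and sheaves}, J. Algebra \textbf{144} (1991), 273--343.
\bibitem{Ha} D. Happel, \emph{A characterization of hereditary categories with tilting object}, Invent. Math. \textbf{144} (2001), 381--398.
\bibitem{HR} D. Happel and C. M. Ringel, \emph{Tilted algebras}, Trans. Amer. Math. Soc. \textbf{274} (1982), 399--443.
\bibitem{HM} G. Hochschild and G. D. Mostow, \emph{Representations and representative functions of Lie groups}, Ann. of Math. \textbf{66} (1957), 495--542.
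\bibitem{HK} A. Hubery and H. Krause, \emph{A categorification of non-crossing partitions}, J. Eur. Math. Soc. \textbf{18} (2016), 2273--2313.
\bibitem{Ke} B. Keller, \emph{Deriving DG categories}, Ann. Sci. \'Ecole Norm. Sup. \textbf{27} (1994), 63--102.
\bibitem{Mu} S. Mukai, \emph{On the moduli space of bundles on K3 surfaces I}, Vector bundles on algebraic varieties (Bombay, 1984), Oxford Univ. Press, 1987, 341--413.
\bibitem{Po} A. Polishchuk, \emph{Moduli of curves as moduli of $A_\infty$-structures}, Duke Math. J. \textbf{166} (2017), 2871--2924.
\bibitem{RVdB} I. Reiten and M. Van den Bergh, \emph{Noetherian hereditary abelian categories satisfying Serre duality}, J. Amer. Math. Soc. \textbf{15} (2002), 295--366.
\bibitem{Ri} C. M. Ringel, \emph{A ray quiver construction of hereditary abelian categories with Serre duality}, Representations of algebra, Vol. II, Beijing Norm. Univ. Press, 2002, 396--416.
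\bibitem{vR08} A.-C. van Roosmalen, \emph{Classification of abelian hereditary directed categories satisfying Serre duality}, Trans. Amer. Math. Soc. \textbf{360} (2008), 2467--2503.
\bibitem{vR12} A.-C. van Roosmalen, \emph{Hereditary uniserial categories with Serre duality}, arXiv:1011.6077.
\bibitem{vR16} A.-C. van Roosmalen, \emph{Numerically finite hereditary categories with Serre duality}, Trans. Amer. Math. Soc. \textbf{368} (2016), 7189--7238.
\bibitem{Sc} A. Schofield, \emph{General representations of quivers}, Proc. London Math. Soc. \textbf{65} (1992), 46--64.
\bibitem{ST} P. Seidel and R. Thomas, \emph{Braid group actions on derived categories of coherent sheaves}, Duke Math. J. \textbf{108} (2001), 37--108.
\bibitem{SW} L. W. Small and R. B. Warfield, \emph{Prime affine algebras of Gelfand--Kirillov dimension one}, J. Algebra \textbf{91} (1984), 386--389.
\bibitem{SVdB} J. T. Stafford and M. Van den Bergh, \emph{Noncommutative curves and noncommutative surfaces}, Bull. Amer. Math. Soc. \textbf{38} (2001), 171--216.
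\end{thebibliography}

\end{document}
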